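\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\def \R {\mathbb{R}}
\def \T {\mathbb{T}}
\def \D {\mathbb{D}}
\def \W {\mathcal{W}}
\def \SL {\mathrm{SL}_{2}(\mathbb{R})}

\title{Large circles equidistribute on almost every translation surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a translation surface and $p$ a regular point of $X$. The circle of radius $t$ about $p$ consists of the endpoints of the straight segments of length $t$ issuing from $p$. Chaika and Hubert proved that on almost every surface these circles equidistribute along a set of radii of density one. We show that no radii need to be removed. More precisely, for every $X$ and $p$, the surfaces in the Teichm\"uller disc of $X$ on which the circles about $p$ fail to equidistribute as $t\to\infty$ form a set of Hausdorff dimension at most one. It follows that the geodesic flow of almost every translation surface is mixing relative to the direction, although no directional flow is mixing.

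These results come from a Tauberian theorem for averages of a bounded function over dilated ellipses, which we derive from decoupling for the light cone. It also applies to fractal sets of directions of dimension greater than $1/2$, and at every point of a uniquely ergodic $\R^{2}$-system.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Strong and weak equidistribution over dilated measures}
Suppose that $(T_{\alpha})_{\alpha\in\R^{m}}$ is an ergodic measure preserving action on a probability space $(X,\mu)$, and that $\nu$ is a Borel probability measure on $\R^{m}$. One speaks of \emph{strong equidistribution} when the averages
\begin{equation}\label{eq:dil}
\int_{\R^{m}}f(T_{t\alpha}x)\,d\nu(\alpha)
\end{equation}
tend to $\int f\,d\mu$ as $t\to\infty$, and of \emph{weak equidistribution} when they do so after a set of $t$ of density zero is discarded. Strong equidistribution at almost every point is known for spheres, by Jones \cite{J} for $m\geq3$ and Lacey \cite{La} for $m=2$, and for measures of Fourier dimension greater than one, by Bj\"orklund \cite{Bj}. Weak equidistribution asks much less of $\nu$. Sun \cite{Sun} showed that, among systems whose double Birkhoff averages converge pointwise, it is governed by the condition that $\nu$ give no mass to hyperplanes. The two notions already differ on nilmanifolds, as Kra, Shah and Sun \cite{KSS} showed.

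The methods behind the two notions are also different. The strong theorems rest on Fourier analysis for an $\R^{m}$-action. The weak theorems average the square of \eqref{eq:dil} in $t$. This requires only information about pairs of directions, but it cannot detect a sparse set of bad radii.

One of the motivations for studying the weak notion was the behavior of circles on translation surfaces \cite{CH}. On a surface with cone points the flows in different directions do not commute, so there is no $\R^{2}$-action to which Lacey's theorem could be applied. The purpose of this paper is to prove strong equidistribution in that setting.

\subsection{Circles on translation surfaces}
Write $\T=\R/2\pi\mathbb{Z}$ and $e_{\theta}=(\cos\theta,\sin\theta)$, and let $d\theta$ denote the Lebesgue measure on $\T$ normalized to have mass one. Let $X$ be a compact connected translation surface with normalized area $\mu$ and set of cone points $\Sigma$. Let $F^{\theta}_{t}$ be the unit speed flow in the direction $e_{\theta}$. For $p\in X\setminus\Sigma$ and all but countably many $\theta$, the point $F^{\theta}_{t}p$ is defined for every $t\geq0$. We say that \emph{the circles about $p$ equidistribute on $X$} if
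\begin{equation}\label{eq:circ}
\lim_{t\to\infty}\int_{\T}f(F^{\theta}_{t}p,\theta)\,d\theta=\int_{\T}\int_{X}f\,d\mu\,d\theta
\qquad\text{for all }f\in C(X\times\T).
\end{equation}
Thus we keep track of the direction as well as the position, and the limit is taken over all real $t$.

On a torus, \eqref{eq:circ} follows from the decay of Bessel functions. In higher genus, every cone point that the circle meets cuts it, and a large circle consists of many short arcs scattered over the surface. Chaika and Hubert \cite{CH} proved that for almost every surface in every Teichm\"uller disc the flows in almost every pair of directions are disjoint. They deduced that circle averages converge along a set of radii of density one. This left open whether the exceptional radii really occur.

We parametrize the Teichm\"uller disc by the open unit disc $\D\subset\R^{2}$. For $y\in\D$ put
$$q_{y}(\theta)=1+y\cdot e_{2\theta},\qquad Q_{y}(re_{\theta})=r^{2}q_{y}(\theta).$$
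Every positive definite quadratic form on $\R^{2}$ is a multiple of exactly one $Q_{y}$. Let $X_{y}=gX$, where $g\in\SL$ is such that $|gv|^{2}$ is a multiple of $Q_{y}(v)$. This defines $X_{y}$ up to a rotation, which does not affect \eqref{eq:circ}. The surface $X_{y}$ has the same points and the same area measure as $X$. Throughout, $\dim$ denotes Hausdorff dimension.

Our main result is the following.

\begin{thm}\label{main}
Let $X$ be any translation surface.
\begin{enumerate}
\item[(i)] For every $p\in X\setminus\Sigma$, the set of $y\in\D$ such that the circles about $p$ do not equidistribute on $X_{y}$ has dimension at most $1$.
\item[(ii)] There is a set $E\subset\D$ with $\dim E\leq1$ such that, for every $y\notin E$, the circles about $\mu$-almost every point equidistribute on $X_{y}$.
\end{enumerate}
\end{thm}

\begin{cor}\label{ae}
For almost every translation surface, with respect to the Masur--Veech measure or any other $\SL$-invariant probability measure on a stratum, the circles about almost every point equidistribute.
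\end{cor}

The geodesic flow $\Phi_{t}(p,\theta)=(F^{\theta}_{t}p,\theta)$ preserves $\mu\times d\theta$ and leaves $\theta$ fixed. By a theorem of Katok \cite{Ka}, none of the flows $F^{\theta}$ is mixing. Nevertheless, Theorem \ref{main} shows that $\Phi$ is typically as mixing as the conservation of $\theta$ allows.

\begin{thm}\label{mix}
Let $X$ be any translation surface and let $E$ be as in Theorem \ref{main}. For every $y\notin E$, the geodesic flow of $X_{y}$ satisfies
$$\lim_{t\to\infty}\int_{\T}\int_{X}(f\circ\Phi_{t})\,h\,d\mu\,d\theta=\int_{\T}\Bigl(\int_{X}f(\cdot,\theta)\,d\mu\Bigr)\Bigl(\int_{X}h(\cdot,\theta)\,d\mu\Bigr)\,d\theta$$
for all $f,h\in L^{2}(\mu\times d\theta)$.
\end{thm}

We do not know whether the exceptional sets are empty. In particular, these theorems do not decide the question for a prescribed surface such as the regular octagon, and the exceptional set in Theorem \ref{main}(i) may depend on $p$.

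\subsection{Dilated ellipses}
A circle on $X_{y}$ is an ellipse on $X$, so Theorem \ref{main} is a statement about dilated measures. We prove it for a larger class of measures. Call a Borel probability measure $\sigma$ on $\T$ \emph{$s$-Frostman} if $\sigma(I)\leq C|I|^{s}$ for some constant $C$ and all arcs $I$. Let $\nu_{y}$ be the image of $\sigma$ under $\theta\mapsto e_{\theta}/\sqrt{q_{y}(\theta)}$. This is a probability measure on the ellipse $\{Q_{y}=1\}$. For a bounded Borel function $u$ on $\R^{2}$, write
$$A^{y}_{t}u=\int_{\R^{2}}u(t\alpha)\,d\nu_{y}(\alpha).$$
The next theorem involves no dynamics. It says that, for most shapes $y$, these averages vary slowly with $t$, which rules out isolated bad radii.

\begin{thm}\label{taub}
Let $1/2<s\leq1$ and let $\sigma$ be $s$-Frostman. Let $u\colon\R^{2}\to\mathbb{C}$ be a bounded Borel function that is continuous on the ray $\{re_{\theta}\colon r>0\}$ for $\sigma$-almost every $\theta$. Then for every $y\in\D$ outside a set of dimension at most $3-2s$, there is $\delta>0$ such that
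$$\sup_{t\leq t'\leq t+\sqrt{t}}|A^{y}_{t'}u-A^{y}_{t}u|=O(t^{-\delta})\qquad\text{as }t\to\infty.$$
In particular, for these $y$,
\begin{equation}\label{eq:short}
\lim_{t\to\infty}\Bigl(A^{y}_{t}u-\frac{1}{\sqrt{t}}\int_{t}^{t+\sqrt{t}}A^{y}_{\tau}u\,d\tau\Bigr)=0.
\end{equation}
\end{thm}

It is essential that no regularity of $u$ in the angular variable is assumed, since the cone points destroy it. Combined with the unique ergodicity of most directional flows, Theorem \ref{taub} gives the following extension of Theorem \ref{main}.

\begin{thm}\label{frac}
Let $X$ be a translation surface, let $1/2<s\leq1$, and let $\sigma$ be $s$-Frostman. For every $p\in X\setminus\Sigma$ and every $y\in\D$ outside a set $E_{p}$ of dimension at most $3-2s$,
\begin{equation}\label{eq:frac}
\lim_{t\to\infty}\int_{\T}f\bigl(F^{\theta}_{t/\sqrt{q_{y}(\theta)}}\,p,\theta\bigr)\,d\sigma(\theta)=\int_{\T}\int_{X}f\,d\mu\,d\sigma\qquad\text{for all }f\in C(X\times\T).
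\end{equation}
Moreover, for every $y$ outside a set of dimension at most $3-2s$, \eqref{eq:frac} holds for $\mu$-almost every $p$.
\end{thm}

The threshold $1/2$ cannot be lowered (Proposition \ref{sharp2}).

\begin{example}
Let $P$ be a polygon whose angles are rational multiples of $\pi$, let $p$ be an interior point, and let $\sigma=d\theta$. Release billiard particles from $p$ with velocities distributed according to $\nu_{y}$. Unfolding turns $P$ into a translation surface whose normalized area projects to that of $P$. By Theorem \ref{frac}, for all $y$ outside a set of dimension at most $1$, the distribution of the particles at time $t$ converges to the normalized area of $P$.
\end{example}

Theorem \ref{taub} also applies to the averages \eqref{eq:dil}. Lacey's theorem fixes the ellipse and discards a null set of points. In a uniquely ergodic system one can instead fix any point and discard a small set of ellipses.

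\begin{thm}\label{ue}
Let $(T_{\alpha})_{\alpha\in\R^{2}}$ be a continuous action on a compact metric space $X$ with a unique invariant probability measure $\mu$, and let $\sigma=d\theta$. For every $x\in X$ and every $y\in\D$ outside a set of dimension at most $1$ (depending on $x$),
$$\lim_{t\to\infty}\int_{\R^{2}}f(T_{t\alpha}x)\,d\nu_{y}(\alpha)=\int_{X}f\,d\mu\qquad\text{for all }f\in C(X).$$
\end{thm}

The proofs rest on two observations. First, the circle averages about $p$ on all the surfaces $X_{y}$ can be read from the single function $u(re_{\theta})=f(F^{\theta}_{r}p,\theta)$. Second, in the coordinates $(\theta,r^{-2})$, the averages of any function over centered ellipses become a superposition of plane waves, and so solve the wave equation in three variables. The shape of the ellipse then plays the role that the center plays in the circular maximal theorem.

The estimate we use for this superposition is of a known type. It goes back to the work of Bourgain \cite{Bo} and Wolff \cite{Wo} on circles, and we obtain it from the decoupling theorem of Bourgain and Demeter \cite{BD}. The same curves, and similar arguments, appear in work on restricted projections \cite{KOV,GGM}. Averaging over the shape of an ellipse was used for distance sets by Hofmann and Iosevich \cite{HI}, and the idea of working within one Teichm\"uller disc is taken from \cite{CH}.

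\subsection{Organization of the paper}
Section \ref{s2} collects what we need about directional flows. In Section \ref{s3} we estimate sums of plane waves and bound the set of shapes on which they are large. The theorems stated above are proved in Section \ref{s4}. Section \ref{s5} discusses the sharpness of the exponents.

\section{Ergodic directions of translation surfaces}\label{s2}

A \emph{saddle connection} is a straight segment joining two cone points, possibly equal. Only countably many directions contain one. Call $\theta$ \emph{good} if it contains no saddle connection and $\mu$ is the only invariant probability measure of $F^{\theta}$. Almost every direction is good by a theorem of Kerckhoff, Masur and Smillie \cite{KMS}. We use the following refinement.

\begin{thm}[Masur \cite{Ma}]\label{masur}
On every translation surface, the set of directions that are not good has dimension at most $1/2$.
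\end{thm}

An $s$-Frostman measure vanishes on sets of dimension less than $s$. So for $s>1/2$, it is carried by the good directions.

Unique ergodicity controls all long orbit segments, wherever they start. This is standard, but we include a proof because the flow is not defined everywhere.

\begin{lem}\label{unif}
Let $\theta$ be good and $f\in C(X)$. The averages of $f$ over any sequence of orbit segments of $F^{\theta}$ that avoid $\Sigma$ and have lengths tending to infinity converge to $\int f\,d\mu$.
\end{lem}

\begin{proof}
Let $m$ be a weak$^{*}$ limit point of the normalized length measures on the segments. We must show that $m=\mu$.

Choose $r_{0}$ so that the $r_{0}$-balls about the cone points are disjoint Euclidean cones, and let $\epsilon<r_{0}$. A visit of an orbit to the $\epsilon$-neighborhood of $\Sigma$ lasts at most $2\epsilon$. Two visits are separated by a time at least $r_{0}-\epsilon$, because the orbit has to leave the cone in between. Hence this neighborhood has $m$-measure at most $2\epsilon/(r_{0}-\epsilon)$, and $m(\Sigma)=0$.

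If $\phi$ is smooth and compactly supported in $X\setminus\Sigma$, its derivative in the direction $e_{\theta}$ has bounded integrals over the segments, and therefore has $m$-integral zero. So in each flow box, $m$ is the product of length and a transverse measure. Finitely many orbits run into $\Sigma$. Each of them has infinite length, since there is no saddle connection, and so it has zero mass, since $m$ is finite. Thus $m$ is an invariant probability measure on the set where the flow is defined for all time, and $m=\mu$.
\end{proof}

\section{Ellipses and the light cone}\label{s3}

In this section $\sigma$ is a fixed $s$-Frostman measure. We write $a\lesssim b$ if $a\leq Cb$, where $C$ may depend on $\sigma$ and on the small parameters $\epsilon$ and $\eta$, but not on the function $U$ or the frequency.

\subsection{Sums of plane waves}
For a bounded Borel function $U\colon\T\times\R\to\mathbb{C}$, define
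$$\W U(\rho,x)=\int_{\T}U(\theta,\rho+x\cdot e_{2\theta})\,d\sigma(\theta),\qquad(\rho,x)\in\R\times\R^{2}.$$
We write $U*h$ for convolution in the second variable. Fix a Schwartz function $\varphi$ on $\R$ whose Fourier transform $\widehat{\varphi}(\tau)=\int\varphi(v)e^{-iv\tau}\,dv$ equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Put
$$\varphi_{j}(v)=2^{j}\varphi(2^{j}v),\qquad\psi_{j}=\varphi_{j}-\varphi_{j-1}.$$
Then $\widehat{\psi_{j}}$ is supported in $\{2^{j-1}\leq|\tau|\leq2^{j+1}\}$. Differentiating under the integral sign shows that, if $|U|\leq1$,
\begin{equation}\label{eq:grad}
|\nabla\W(U*\varphi_{j})|+|\nabla\W(U*\psi_{j})|\lesssim2^{j}.
\end{equation}

We use decoupling for the cone in $\R^{3}$ in the following form.\footnote{The theorem is stated in \cite{BD} for disjoint sectors of a neighborhood of the cone truncated to $1\leq\tau\leq2$. One passes to the form used here by rescaling, cutting the range of $\tau$ into boundedly many pieces, and splitting the arcs into boundedly many separated families.}

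\begin{thm}[Bourgain and Demeter \cite{BD}, Theorem 1.2]\label{dec}
Let $\lambda\geq1$, and partition $\T$ into $\lceil\lambda^{1/2}\rceil$ equal arcs. For each arc $K$, let $G_{K}\in L^{6}(\R^{3})$ have Fourier support in the $1$-neighborhood of
$$\{\tau(1,e_{\phi})\colon\lambda/2\leq\tau\leq2\lambda,\ \phi\in K\}.$$
Then for every $\epsilon>0$,
$$\Bigl\Vert\sum_{K}G_{K}\Bigr\Vert_{6}\leq C_{\epsilon}\lambda^{\epsilon}\Bigl(\sum_{K}\Vert G_{K}\Vert_{6}^{2}\Bigr)^{1/2}.$$
\end{thm}

Let $B$ be the ball of radius $3$ about the origin in $\R^{3}$.

\begin{prop}\label{L6}
For every $\epsilon>0$, every $j\geq1$ and every Borel function $U$ with $|U|\leq1$,
$$\int_{B}|\W(U*\psi_{j})|^{6}\lesssim2^{-(2s-\epsilon)j}.$$
\end{prop}

\begin{proof}
Let $\lambda=2^{j}$. Split $\psi_{j}=\psi_{j}^{+}+\psi_{j}^{-}$ according to the sign of the frequency. Both parts have $L^{1}$ norm independent of $j$. We treat $\psi_{j}^{+}$; the same argument applies to $\psi_{j}^{-}$ after complex conjugation. We also treat $\theta\in[0,\pi)$ and $\theta\in[\pi,2\pi)$ separately. The two cases are identical, so consider the first.

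Fix a Schwartz function $\chi$ on $\R^{3}$ with $|\chi|\geq1$ on $B$ and with $\widehat{\chi}$ supported in the unit ball. For an arc $I\subset[0,\pi)$, let
$$G_{I}(\rho,x)=\chi(\rho,x)\int_{I}(U*\psi_{j}^{+})(\theta,\rho+x\cdot e_{2\theta})\,d\sigma(\theta).$$
Then
\begin{equation}\label{eq:pt}
|G_{I}|\lesssim\sigma(I)\,|\chi|.
\end{equation}
For each $\theta$, the integrand is a bounded function of $(\rho,x)$ with Fourier support in the segment $\{\tau(1,e_{2\theta})\colon\lambda/2\leq\tau\leq2\lambda\}$. So $\widehat{G_{I}}$ is supported in the $1$-neighborhood of the union of these segments over $\theta\in I$.

Put $n=\lceil\lambda^{1/2}\rceil$. Partition $[0,\pi)$ into $n$ equal arcs $I$, and each $I$ into $n$ equal arcs $J$. Then $\sigma(I)\lesssim\lambda^{-s/2}$ and $\sigma(J)\lesssim\lambda^{-s}$.

Suppose that $\tau(1,e_{2\theta})$ and $\tau'(1,e_{2\theta'})$ are within distance $2$, where $\tau,\tau'\geq\lambda/2$. Then $|\tau-\tau'|\leq2$, and hence $|e_{2\theta}-e_{2\theta'}|\leq8/\lambda$. The arcs $J$ have length comparable to $1/\lambda$, so the supports of the functions $\widehat{G_{J}}$ have bounded overlap. By Plancherel's theorem and \eqref{eq:pt},
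$$\Vert G_{I}\Vert_{2}^{2}\lesssim\sum_{J\subset I}\Vert G_{J}\Vert_{2}^{2}\lesssim\sum_{J\subset I}\sigma(J)^{2}\lesssim\lambda^{-s}\sigma(I).$$
Using \eqref{eq:pt} once more,
$$\Vert G_{I}\Vert_{6}^{6}\leq\Vert G_{I}\Vert_{\infty}^{4}\Vert G_{I}\Vert_{2}^{2}\lesssim\lambda^{-s}\sigma(I)^{5}\lesssim\lambda^{-2s}\sigma(I)^{3}.$$
Therefore
$$\sum_{I}\Vert G_{I}\Vert_{6}^{2}\lesssim\lambda^{-2s/3}\sum_{I}\sigma(I)\leq\lambda^{-2s/3}.$$
Theorem \ref{dec}, applied with the arcs $K=2I$ and with $\epsilon/6$ in place of $\epsilon$, gives $\Vert\sum_{I}G_{I}\Vert_{6}^{6}\lesssim\lambda^{\epsilon-2s}$. Since $|\chi|\geq1$ on $B$, the proposition follows.
\end{proof}

\subsection{Exceptional shapes}
For $y\in\D$ and $\rho>0$ we have
$$\W U(\rho,\rho y)=\int_{\T}U(\theta,\rho q_{y}(\theta))\,d\sigma(\theta).$$
So the dilates of one ellipse will correspond to the points of one ray in $\R^{3}$. The next lemma bounds the set of rays on which a high frequency piece is large somewhere.

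\begin{lem}\label{cover}
Let $\eta>0$, $j\geq1$ and $|U|\leq1$. The set
$$E_{\eta}(U,j)=\Bigl\{y\in\D\colon\sup_{1/16\leq\rho\leq1}|\W(U*\psi_{j})(\rho,\rho y)|>2^{-\eta j}\Bigr\}$$
can be covered by $\lesssim2^{(3-2s+10\eta)j}$ sets of diameter $\lesssim2^{-j}$.
\end{lem}

\begin{proof}
Write $\lambda=2^{j}$ and $W=\W(U*\psi_{j})$. By \eqref{eq:grad}, $|\nabla W|\leq C_{1}\lambda$ for a constant $C_{1}\geq1$. Let
$$Z=\{(\rho,x)\colon1/16\leq\rho\leq1,\ |x|\leq1,\ |W(\rho,x)|>\lambda^{-\eta}\},\qquad r=\frac{\lambda^{-1-\eta}}{2C_{1}}.$$
Choose a maximal $2r$-separated subset of $Z$, with $N$ points. The open balls of radius $r$ about these points are disjoint and contained in $B$, and $|W|\geq\lambda^{-\eta}/2$ on each of them. Proposition \ref{L6} with $\epsilon=\eta$ gives
$$N\,\lambda^{-3-3\eta}\,\lambda^{-6\eta}\lesssim\lambda^{-2s+\eta},$$
that is, $N\lesssim\lambda^{3-2s+10\eta}$. The balls of radius $2r$ about the same points cover $Z$. Finally, $E_{\eta}(U,j)$ is contained in the image of $Z$ under $(\rho,x)\mapsto x/\rho$, and this map is Lipschitz on $Z$ with an absolute constant.
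\end{proof}

\section{Proof of the main theorems}\label{s4}

We begin with the Tauberian theorem.

\begin{proof}[Proof of Theorem \ref{taub}]
We may assume that $|u|\leq1$. For each integer $k\geq1$, define
$$U_{k}(\theta,v)=u(2^{k}v^{-1/2}e_{\theta})\quad\text{if }v>0,\qquad U_{k}(\theta,v)=0\quad\text{if }v\leq0.$$
For $2^{k}\leq t\leq2^{k+2}$, put $\rho=4^{k}/t^{2}\in[1/16,1]$. Then
$$\W U_{k}(\rho,\rho y)=\int_{\T}u\bigl(t\,q_{y}(\theta)^{-1/2}e_{\theta}\bigr)\,d\sigma(\theta)=A^{y}_{t}u.$$
For $\sigma$-almost every $\theta$, the function $U_{k}(\theta,\cdot)$ is bounded and is continuous on $(0,\infty)$. For these $\theta$, $(U_{k}*\varphi_{j})(\theta,v)\to U_{k}(\theta,v)$ as $j\to\infty$ at every $v>0$. Let $j_{k}=\lceil k/4\rceil$. By dominated convergence, for every $y\in\D$ and every $t\in[2^{k},2^{k+2}]$,
\begin{equation}\label{eq:split}
A^{y}_{t}u=\W(U_{k}*\varphi_{j_{k}})(\rho,\rho y)+\sum_{j>j_{k}}\W(U_{k}*\psi_{j})(\rho,\rho y).
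\end{equation}

For $\eta>0$, let
$$E_{\eta}=\bigcap_{j_{0}\geq1}\ \bigcup_{j\geq j_{0}}\ \bigcup_{1\leq k\leq4j}E_{\eta}(U_{k},j).$$
If $d>3-2s+10\eta$, then $\sum_{j}j\,2^{(3-2s+10\eta)j}\,2^{-dj}<\infty$. By Lemma \ref{cover}, $E_{\eta}$ therefore has zero $d$-dimensional Hausdorff measure. Hence $E=\bigcap_{\eta>0}E_{\eta}$ has dimension at most $3-2s$.

Let $y\notin E$, and choose $\eta$ with $y\notin E_{\eta}$. Every term of the series in \eqref{eq:split} has $k\leq4j$. So, once $k$ is large, the $j$-th term is at most $2^{-\eta j}$ in absolute value for all $j>j_{k}$ and all $\rho\in[1/16,1]$. The sum of the series is then $O(2^{-\eta k/4})$.

Now let $2^{k}\leq t<2^{k+1}$ and $t\leq t'\leq t+\sqrt{t}$. Then $t'\leq2^{k+2}$, and the corresponding parameters satisfy $|\rho-\rho'|=O(2^{-k/2})$. By \eqref{eq:grad}, the first term of \eqref{eq:split} changes by $O(2^{k/4}2^{-k/2})$ between $t$ and $t'$. Altogether,
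$$|A^{y}_{t'}u-A^{y}_{t}u|=O(2^{-k/4}+2^{-\eta k/4}),$$
which proves the theorem with $\delta=\min(1,\eta)/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{frac}]
Fix $p\in X\setminus\Sigma$ and $f\in C(X\times\T)$. For $r>0$, set
$$u(re_{\theta})=f(F^{\theta}_{r}p,\theta)$$
if the forward orbit of $p$ in the direction $\theta$ avoids $\Sigma$. Set $u=0$ at the origin and on the remaining countably many rays, which have $\sigma$-measure zero. The point $F^{\theta}_{r}p$ depends continuously on $(p,\theta,r)$ on the open set where the segment avoids $\Sigma$. So $u$ is a bounded Borel function, continuous on every ray, and the integral on the left of \eqref{eq:frac} equals $A^{y}_{t}u$.

For every $y\in\D$,
$$\frac{1}{\sqrt{t}}\int_{t}^{t+\sqrt{t}}A^{y}_{\tau}u\,d\tau=\int_{\T}\Bigl(\frac{1}{\sqrt{t}}\int_{t}^{t+\sqrt{t}}f\bigl(F^{\theta}_{\tau/\sqrt{q_{y}(\theta)}}\,p,\theta\bigr)\,d\tau\Bigr)\,d\sigma(\theta).$$
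The inner expression is the average of $f(\cdot,\theta)$ over an orbit segment of length $\sqrt{t/q_{y}(\theta)}$. By Theorem \ref{masur} and Lemma \ref{unif}, it tends to $\int f(\cdot,\theta)\,d\mu$ for $\sigma$-almost every $\theta$. By dominated convergence, the whole expression tends to $\iint f\,d\mu\,d\sigma$. By \eqref{eq:short}, $A^{y}_{t}u$ has the same limit for all $y$ outside a set of dimension at most $3-2s$.

Let $E_{p}$ be the union of these exceptional sets as $f$ ranges over a countable dense subset of $C(X\times\T)$. Uniform approximation gives \eqref{eq:frac} for all $f$ when $y\notin E_{p}$. This proves the first assertion.

For the second, let $\mathcal{B}$ be the set of pairs $(y,p)$ for which \eqref{eq:frac} fails. The integrals in \eqref{eq:frac} are Borel in $(y,p)$ and continuous in $t$. So \eqref{eq:frac} can be tested with rational $t$ and countably many $f$, and $\mathcal{B}$ is Borel. Hence so is
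$$Y=\bigl\{y\in\D\colon\mu\{p\colon(y,p)\in\mathcal{B}\}>0\bigr\}.$$
If $\dim Y>3-2s$, Frostman's lemma provides a probability measure $m$ on $Y$ that vanishes on all sets of dimension at most $3-2s$. Integrating first in $p$ gives $(m\times\mu)(\mathcal{B})>0$. Integrating first in $y$ gives $(m\times\mu)(\mathcal{B})=0$, by the first assertion. This contradiction shows that $\dim Y\leq3-2s$.
\end{proof}

We are now ready to prove the results on circles.

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{frac} with $\sigma=d\theta$ and $s=1$. It is enough to show that \eqref{eq:frac} for a pair $(y,p)$ implies that the circles about $p$ equidistribute on $X_{y}$.

Write $X_{y}=gX$, where $|gv|^{2}=c\,Q_{y}(v)$. Let $\omega(\theta)$ be the direction of $ge_{\theta}$, so that $\omega$ is an orientation preserving diffeomorphism of $\T$. The segment of $X_{y}$ that starts at $p$ with direction $\omega(\theta)$ and length $t$ is the segment of $X$ that starts at $p$ with direction $\theta$ and length $t/\sqrt{c\,q_{y}(\theta)}$. By a change of variables, the average of $f\in C(X\times\T)$ over the circle of radius $t$ on $X_{y}$ is
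$$\int_{\T}\widetilde{f}\bigl(F^{\theta}_{t/\sqrt{c\,q_{y}(\theta)}}\,p,\theta\bigr)\,d\theta,\qquad\text{where }\widetilde{f}(z,\theta)=f(z,\omega(\theta))\,\omega'(\theta).$$
The function $\widetilde{f}$ is continuous. By \eqref{eq:frac}, this average tends to $\iint\widetilde{f}\,d\mu\,d\theta=\iint f\,d\mu\,d\theta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ae}]
Let $\mathcal{G}$ be the set of surfaces in the stratum on which the circles about almost every point equidistribute. Working in local families of surfaces, one sees as in the proof of Theorem \ref{frac} that $\mathcal{G}$ is Borel. The map $g\mapsto y$ is a smooth submersion from $\SL$ onto $\D$, so Theorem \ref{main}(ii) shows that, for every $X$, we have $gX\in\mathcal{G}$ for Haar almost every $g$. If $\mathbb{P}$ is an invariant probability measure, Fubini's theorem gives $\mathbb{P}(g^{-1}\mathcal{G})=1$ for almost every $g$. Hence $\mathbb{P}(\mathcal{G})=1$.
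\end{proof}

\begin{proof}[Proof of Theorem \ref{mix}]
We work on $X_{y}$. Suppose first that $f$ is continuous and that $h(p,\theta)=h_{1}(p)h_{2}(\theta)$ with $h_{1}$ and $h_{2}$ continuous. Then
$$\iint(f\circ\Phi_{t})\,h\,d\mu\,d\theta=\int_{X}h_{1}(p)\Bigl(\int_{\T}f(F^{\theta}_{t}p,\theta)h_{2}(\theta)\,d\theta\Bigr)\,d\mu(p).$$
For almost every $p$, the inner integral tends to $\iint fh_{2}\,d\mu\,d\theta$. Dominated convergence gives the claimed limit. Such functions $f$ and $h$ span dense subspaces of $L^{2}$, and $\Phi_{t}$ acts isometrically on $L^{2}$, so the general case follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ue}]
Apply Theorem \ref{taub} to $u(\alpha)=f(T_{\alpha}x)$, with $f$ in a countable dense subset of $C(X)$. By \eqref{eq:short}, it suffices to show that $t^{-1/2}\int_{t}^{t+\sqrt{t}}A^{y}_{\tau}u\,d\tau\to\int f\,d\mu$ for every $y\in\D$.

In polar coordinates, this average equals $\int_{\R^{2}}u\,\kappa_{t}$, where $\kappa_{t}$ is the probability density
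$$\kappa_{t}(re_{\theta})=\frac{\sqrt{q_{y}(\theta)}}{2\pi r\sqrt{t}}\ \mathbf{1}\bigl\{t\leq r\sqrt{q_{y}(\theta)}\leq t+\sqrt{t}\bigr\}.$$
A fixed translation changes the first factor by a relative amount $O(1/t)$ on the annulus, and changes the annulus by a proportion $O(t^{-1/2})$ of its area. So $\Vert\kappa_{t}(\cdot+\beta)-\kappa_{t}\Vert_{1}\to0$ for each $\beta\in\R^{2}$. Every weak$^{*}$ limit point of the measures $\int\delta_{T_{\alpha}x}\,\kappa_{t}(\alpha)\,d\alpha$ is therefore invariant, and must equal $\mu$.
\end{proof}

\section{Sharpness of the exponents}\label{s5}

We first show that the bound on the dimension in Theorem \ref{taub} is attained for Lebesgue measure. Any improvement of the bound in Theorem \ref{main} must therefore use more about $u$ than its boundedness and its cancellation along rays.

\begin{prop}\label{sharp1}
Let $\sigma=d\theta$. There is a bounded continuous function $u$ on $\R^{2}$ whose integrals over radial segments $\{re_{\theta}\colon R\leq r\leq R'\}$, $R'\leq2R$, are uniformly bounded, and for which \eqref{eq:short} fails for all $y$ in a line segment.
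\end{prop}

\begin{proof}
For $\tau\geq1$, let $\gamma(\tau)=(\frac14\sin\log\tau,0)$ and $r_{\theta}(\tau)=\tau/\sqrt{q_{\gamma(\tau)}(\theta)}$. Since $q_{\gamma(\tau)}\geq3/4$,
$$\frac{5}{6}\leq\frac{d\log r_{\theta}}{d\log\tau}\leq\frac{7}{6}.$$
So the ellipses $\{Q_{\gamma(\tau)}=\tau^{2}\}$, $\tau\geq1$, foliate the complement of the open unit disc. Let $u=e^{i\tau}$ on the ellipse with parameter $\tau$, and $u=e^{i}$ in the disc.

We have $r_{\theta}'=O(1)$ and $r_{\theta}''=O(1/\tau)$ uniformly in $\theta$. Integration by parts in $\int e^{i\tau}r_{\theta}'(\tau)\,d\tau$ gives the bound on radial segments. It follows that $t^{-1/2}\int_{t}^{t+\sqrt{t}}A^{y}_{\tau}u\,d\tau\to0$ for every $y\in\D$. On the other hand, if $y=(b,0)$ with $|b|\leq1/4$, there are arbitrarily large $t$ with $\gamma(t)=y$, and for these $|A^{y}_{t}u|=1$.
\end{proof}

The condition $s>1/2$ enters the proof of Theorem \ref{frac} twice: it makes $3-2s$ less than $2$, and it allows the use of Theorem \ref{masur}. Below this threshold the conclusion can fail for every shape.

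\begin{prop}\label{sharp2}
For every $0<s<1/2$ there are a translation surface $X$, a point $p\in X\setminus\Sigma$ and an $s$-Frostman measure $\sigma$ such that \eqref{eq:frac} fails for every $y\in\D$.
\end{prop}

\begin{proof}
By a theorem of Cheung \cite{Ch}, there is a translation surface $X$ on which the set $N$ of directions that are not ergodic for $\mu$ has dimension $1/2$. Let $(f_{i})$ be a dense sequence of real continuous functions on $X$. Whenever the forward orbit is defined, put
$$L_{i}(p,\theta)=\liminf_{T\to\infty}\frac{1}{T}\int_{0}^{T}f_{i}(F^{\theta}_{t}p)\,dt.$$
By Birkhoff's theorem, $\theta\in N$ if and only if $L_{i}(\cdot,\theta)>\int f_{i}\,d\mu$ on a set of positive measure for some $i$. In particular $N$ is Borel, so it carries an $s$-Frostman measure $\sigma_{0}$. By Fubini's theorem, there are $i$ and $p$ such that
$$\Theta=\Bigl\{\theta\colon L_{i}(p,\theta)>\int f_{i}\,d\mu\Bigr\}$$
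has positive $\sigma_{0}$-measure. Let $\sigma$ be the normalized restriction of $\sigma_{0}$ to $\Theta$, which is again $s$-Frostman. For every $y\in\D$, Fatou's lemma gives
$$\liminf_{T\to\infty}\frac{1}{T}\int_{0}^{T}\int_{\T}f_{i}\bigl(F^{\theta}_{t/\sqrt{q_{y}(\theta)}}\,p\bigr)\,d\sigma(\theta)\,dt\geq\int_{\T}L_{i}(p,\theta)\,d\sigma(\theta)>\int f_{i}\,d\mu.$$
So \eqref{eq:frac} fails for $f_{i}$, even in the Ces\`aro sense.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bj} M. Bj\"orklund. \emph{Ergodic theorems for homogeneous dilations}. In: Random Walks, Boundaries and Spectra, Progress in Probability \textbf{64}, Birkh\"auser, Basel, 2011.

\bibitem{Bo} J. Bourgain. \emph{Averages in the plane over convex curves and maximal operators}. J. Anal. Math. \textbf{47} (1986), 69--85.

\bibitem{BD} J. Bourgain and C. Demeter. \emph{The proof of the $l^{2}$ decoupling conjecture}. Ann. of Math. (2) \textbf{182} (2015), 351--389.

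\bibitem{CH} J. Chaika and P. Hubert. \emph{Circle averages and disjointness in typical translation surfaces on every Teichm\"uller disc}. Bull. Lond. Math. Soc. \textbf{49} (2017), 755--769.

\bibitem{Ch} Y. Cheung. \emph{Hausdorff dimension of the set of nonergodic directions}. Ann. of Math. (2) \textbf{158} (2003), 661--678.

\bibitem{GGM} S. Gan, L. Guth and D. Maldague. \emph{An exceptional set estimate for restricted projections to lines in $\R^{3}$}. J. Geom. Anal. \textbf{34} (2024).

\bibitem{HI} S. Hofmann and A. Iosevich. \emph{Circular averages and Falconer/Erd\H{o}s distance conjecture in the plane for random metrics}. Proc. Amer. Math. Soc. \textbf{133} (2005), 133--143.

\bibitem{J} R. L. Jones. \emph{Ergodic averages on spheres}. J. Anal. Math. \textbf{61} (1993), 29--45.

\bibitem{KOV} A. K\"aenm\"aki, T. Orponen and L. Venieri. \emph{A Marstrand-type restricted projection theorem in $\R^{3}$}. arXiv:1708.04859.

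\bibitem{Ka} A. Katok. \emph{Interval exchange transformations and some special flows are not mixing}. Israel J. Math. \textbf{35} (1980), 301--310.

\bibitem{KMS} S. Kerckhoff, H. Masur and J. Smillie. \emph{Ergodicity of billiard flows and quadratic differentials}. Ann. of Math. (2) \textbf{124} (1986), 293--311.

\bibitem{KSS} B. Kra, N. Shah and W. Sun. \emph{Equidistribution of dilated curves on nilmanifolds}. J. Lond. Math. Soc. (2) \textbf{98} (2018), 708--732.

\bibitem{La} M. T. Lacey. \emph{Ergodic averages on circles}. J. Anal. Math. \textbf{67} (1995), 199--206.

\bibitem{Ma} H. Masur. \emph{Hausdorff dimension of the set of nonergodic foliations of a quadratic differential}. Duke Math. J. \textbf{66} (1992), 387--442.

\bibitem{Sun} W. Sun. \emph{Weak ergodic averages over dilated measures}. arXiv:1809.06916.

\bibitem{Wo} T. Wolff. \emph{Local smoothing type estimates on $L^{p}$ for large $p$}. Geom. Funct. Anal. \textbf{10} (2000), 1237--1288.

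\end{thebibliography}
\end{document}
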